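\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\title{Splitting of the Einstein flow along a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an expanding vacuum spacetime with compact Cauchy surfaces can break into two pieces along an incompressible torus. For an open set of polarized $U(1)$ symmetric data on the product of a circle and a surface of higher genus, the development is future complete with curvature of order $t^{-2}$, its constant mean curvature slices have diameter of order $t\log t$, and the rescaled slices converge to two cusped hyperbolic surfaces.
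\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed three-manifold and let $\mathbf g$ be a Ricci flat Lorentzian metric on $[t_0,\infty)\times M$ whose slices $M_t$ are spacelike with constant mean curvature $2/t$. The family $g_t$ of induced metrics is called an Einstein flow. It is of type III if
$$|\Rm|\le Ct^{-2},$$
where the curvature of $\mathbf g$ is measured in orthonormal frames adapted to the slices. In the picture proposed by Fischer--Moncrief \cite{FM} and Anderson \cite{An}, the rescaled metrics $t^{-2}g_t$ cut $M$ along tori into hyperbolic pieces and collapsed pieces. Two basic questions about this picture have, to our knowledge, remained open. Is there any Einstein flow on a closed manifold in which two pieces separate from each other? And if $M$ carries a single Thurston geometry, must a type III flow stay in one piece, in the sense that $\diam(M,g_t)=O(t)$? This bound is a hypothesis in Lott's description of collapsed limits \cite{Lo}.

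The natural test case is $M=\Sigma\times S^1$, where $\Sigma$ is a closed oriented surface of genus at least two. A metric is called polarized if the rotations and reflections of $S^1$ are isometries. Choquet-Bruhat and Moncrief \cite{CBM} proved future global existence for small polarized data and showed that the conformal class of $\Sigma$ then stays in a compact subset of Teichmüller space. Their smallness condition depends on the initial conformal class, and their work leaves open whether the conformal class of a global solution can degenerate. We show that it can, and that this behavior is stable. The answer to the first question is therefore yes, and the answer to the second is no.

From here on $\gamma\subset\Sigma$ is a noncontractible simple closed curve which separates $\Sigma$ into two components $\Sigma_+$ and $\Sigma_-$. The space of polarized data is defined in section 2.

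\begin{thm}\label{main1}
There is a nonempty $C^\infty$ open set of polarized vacuum data on $\Sigma\times S^1$ with the following properties. The maximal globally hyperbolic development is future causally geodesically complete. The future of one of its Cauchy surfaces is foliated by $S^1$ invariant Cauchy surfaces $M_t$ of constant mean curvature $2/t$. There are constants $c,C>0$ such that for all large $t$
$$c\le t^2\max_{M_t}|\Rm|\le C,\qquad c\,t\log t\le \diam(M_t,g_t)\le C\,t\log t.$$
\end{thm}

The data can be chosen with arbitrarily small energy, and locally arbitrarily close to the data of the flat spacetime $-dt^2+t^2h_{\rm hyp}+dz^2$. Near the points of largest curvature the rescaled flow never becomes flat. It is not close to a Kasner flow either, since its second fundamental form $k$ has eigenvalues close to $t^{-1}(1,1,0)$, whereas $|k|=\tr k$ for Kasner flows. These are the models which occur in \cite{Lo} under the diameter bound.

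We also determine the two pieces.

\begin{thm}\label{main2}
For the solutions of theorem \ref{main1} there are points $x_\pm\in\Sigma_\pm$ such that the following holds, with $p_\pm(t)\in M_t$ any points above $x_\pm$.
\begin{enumerate}
\item As $t\to\infty$, $(M_t,t^{-2}g_t,p_\pm(t))$ converges in the pointed Gromov--Hausdorff sense to a complete hyperbolic surface of finite area which is diffeomorphic to $\Sigma_\pm$.
\item For large $t$ the distance from $p_+(t)$ to $p_-(t)$ is at least $c\,t\log t$. The lengths of the circles through these points converge to two different positive numbers.
\item In the hyperbolic metric conformal to $M_t/S^1$, the geodesic homotopic to $\gamma$ has length at most $Ct^{-\kappa}$ for some $\kappa>0$. In particular the conformal class leaves every compact subset of moduli space.
\end{enumerate}
\end{thm}

The proof is modelled on Schiemanowski's proof of the stability of the spinor flow \cite{Sch}. There an optimal Łojasiewicz inequality yields exponential decay of the energy, a regularity estimate transfers the decay to a strong norm, and the resulting finite length keeps the flow in the region where the inequality holds. We use this scheme in a region which contains no critical point. Suppose the circles have different lengths on the two sides of a thin annulus around $\gamma$. We prove an optimal Łojasiewicz inequality in this situation, with a constant that stays bounded as the annulus pinches. The energy then decays so quickly that the two lengths have no time to equalize, and the only way left for it to tend to zero is for the annulus to pinch. Since the equations are hyperbolic, parabolic regularity is replaced by higher order energy estimates, which must be uniform under collapse.

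The separation of two cusped hyperbolic three-manifolds through a torus neck was proposed by Anderson, and a noncompact model of such a neck was studied by Reiris and Bellati \cite{Re,BR}. Our pieces are collapsed, and we do not solve that version of the problem. We also make no claim about perturbations which break the symmetry. The diameter question is the counterpart of a question of Bamler on the Ricci flow \cite{Ba}. Our corrected energies follow \cite{CBM} and \cite{AM}, and the way we combine a Łojasiewicz inequality with a damped equation of second order is due to Haraux and Jendoubi \cite{HJ}. The quantity $G$ below is essentially the dissipation of warped product Ricci flow found by Lott and Sesum \cite{LS}. That a map which stretches a collar drives it to pinch is known from Teichmüller harmonic map flow \cite{RR}.

\section{The polarized Einstein equations and the reduced flow}
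We recall the reduction to $2+1$ dimensions from \cite{CBM} and \cite{CB}. Let $\bar g$ be a Lorentzian metric and $u$ a function on the product of an interval with $\Sigma$. The metric
$$\mathbf g=e^{-\sqrt2u}\,\bar g+e^{\sqrt2u}\,dz^2,\qquad z\in\R/2\pi\mathbb Z,$$
is Ricci flat if and only if $\Ric(\bar g)=du\otimes du$ and $\Box_{\bar g}u=0$. We write
$$\bar g=e^{2\tau}(-N^2d\tau^2+h)$$
and require the slices to have mean curvature $2e^{-\tau}$ with respect to $\bar g$. Their second fundamental form is then $e^\tau(h+\sigma)$ with $\sigma$ trace free. These slices do not have constant mean curvature for $\mathbf g$. The slices $M_t$ will be constructed in section 7.

From now on a dot denotes $\partial_\tau$. All other operations refer to $(\Sigma,h(\tau))$, $K$ is its Gauss curvature, and $T^\circ$ is the trace free symmetric part of $T$. Put
$$n=N-1,\quad v=N^{-1}\dot u,\quad W=(\sigma,v,du),\quad \rho=|\sigma|^2+v^2,\quad P=(du\otimes du)^\circ.$$
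The Gauss and Codazzi equations give the constraints
\begin{equation}\label{con}
K=-1+\tfrac12|W|^2,\qquad \dv\sigma=v\,du,
\end{equation}
and the remaining equations are
\begin{align}
\Delta n&=2n+N\rho,\label{lapse}\\
\dot h&=2nh+2N\sigma=:q,& \dot\sigma&=-(1+2n)\sigma+(\nabla^2n)^\circ+NP,\label{evh}\\
\dot u&=Nv,& \dot v&=-(1+2n)v+\dv(N\,du).\label{evu}
\end{align}
In the equation for $\dot\sigma$, tensors are regarded as endomorphisms. We call this system the \emph{reduced flow}. By \emph{polarized data} we mean a smooth solution $(h,\sigma,u,v)$ of \eqref{con}.

Polarized data at $\tau=0$ determine a unique smooth solution for a short time. Indeed, they have a globally hyperbolic development \cite{CB}. The operator $\Delta-2-\rho$ is invertible, so the implicit function theorem gives a local foliation by slices of constant mean curvature, and we identify these along their normals.

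We will use the quantities
$$D=\int\rho,\qquad E=\int|du|^2,\qquad \mc E=\tfrac12(D+E),\qquad G=\int\big((\Delta u)^2+|du|^4\big).$$
By \eqref{con} and Gauss--Bonnet, $\mc E=\operatorname{Area}(h)+2\pi\chi(\Sigma)$. Integrating \eqref{lapse} therefore gives
\begin{equation}\label{mono}
\dot{\mc E}=2\int n=-\int N\rho.
\end{equation}
The $L^2$ gradient of $E$ with respect to $(h,u)$ is $-(P,2\Delta u)$, and $|P|^2=\frac12|du|^4$. So $G$ is comparable to the squared norm of this gradient, and \eqref{evh}, \eqref{evu} describe a damped motion in the potential $E$.

\section{Analytical setup}
We write $\|T\|$ for the $L^2$ norm of a tensor. All norms are taken with respect to the current metric $h$ and its connection. Since $h$ will degenerate, we can only use inequalities which do not involve the injectivity radius. By Hamilton's interpolation inequalities \cite[Corollaries 12.6 and 12.7]{Ha}, on every closed surface
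\begin{align}
\big\||\nabla^aS|\,|\nabla^bT|\big\|&\le C\big(\|S\|_{C^0}\|T\|_{H^{a+b}}+\|T\|_{C^0}\|S\|_{H^{a+b}}\big),\label{moser}\\
\|T\|_{H^{j-1}}&\le\epsilon\|T\|_{H^j}+C_\epsilon\|T\|,\label{interp}
\end{align}
with constants independent of the metric. Our metrics will have bounded negative curvature. Hölder norms and interior elliptic estimates are always taken on the universal cover, where the injectivity radius is infinite.

Letting the Fenchel--Nielsen length of $\gamma$ tend to zero, we fix hyperbolic metrics $h^\ell$ on $\Sigma$ in which $\gamma$ is a geodesic of length $\ell$, and which converge smoothly on compact subsets of $\Sigma\setminus\gamma$ to a complete hyperbolic metric $h_*$, see \cite[Chapter IV]{Hu}. We also fix a closed annular neighborhood $A$ of $\gamma$. Let $\Omega_\pm$ be the closure of $\Sigma_\pm\setminus A$, let $\Omega=\Omega_+\cup\Omega_-$, and let $r$ be the $h$-distance to $\Omega$. The degeneration is measured by the capacity
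$$\lambda=\min\big\{\|dw\|^2 : w \text{ Lipschitz},\ w=0\text{ on }\Omega_-,\ w=1\text{ on }\Omega_+\big\},$$
which is the reciprocal of the conformal modulus of $A$. Let $\ell(h)$ be the length of the geodesic homotopic to $\gamma$ in the hyperbolic metric conformal to $h$. The annulus $A$ lifts to the annular cover, whose modulus is $\pi/\ell(h)$. Hence
\begin{equation}\label{modulus}
\ell(h)\le\pi\lambda.
\end{equation}

We call $h$ \emph{controlled} if
$$-1\le K\le-\tfrac78,\qquad \tfrac14h_*\le h\le4h_*\text{ on }\Omega,\qquad\lambda\le1.$$
Unless stated otherwise, the positive constants $c,C$ depend only on $A$, $h_*$ and the order of differentiation.

\begin{lemma}[Poincaré inequalities]\label{poincare}
Let $h$ be controlled and let $\phi$ be Lipschitz. If $\phi=0$ on $\Omega$, then $\|\phi\|\le3\|d\phi\|$. If $\phi$ has $h_*$-mean zero on both $\Omega_+$ and $\Omega_-$, then $\|\phi\|\le C\|d\phi\|$.
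\end{lemma}
\begin{proof}
Fix an open annular neighborhood $A'$ of $A$ and suppose $\phi$ is supported in $A'$. A component of the preimage of $A'$ in the universal cover of $\Sigma$ is an infinite cyclic cover of $A'$. Lift $\phi$ to it and cut it off outside $j$ consecutive fundamental domains. By McKean's theorem \cite{McK}, the bottom of the spectrum of a complete simply connected surface with $K\le-\frac78$ is at least $\frac7{32}>\frac19$. Dividing the resulting inequality by $j$ and letting $j\to\infty$ gives $\|\phi\|\le3\|d\phi\|$. This proves the first claim.

In the second case $\|\phi\|_{L^2(\Omega)}\le C\|d\phi\|$ by the Poincaré inequality of $(\Omega_\pm,h_*)$. Let $\zeta$ be a fixed cutoff function supported in $A'$ and equal to $1$ on $A$. Then
$$\|\phi\|_{L^2(A)}\le3\|d(\zeta\phi)\|\le C\|d\phi\|+C\|\phi\|_{L^2(\Omega)}.\qedhere$$
\end{proof}

\begin{lemma}[Sobolev inequality]\label{sobolev}
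Let $h$ be controlled. For every point $x$ and every tensor $T$,
$$|B(x,1)|\ge c\max\{e^{-r(x)},\lambda\},\qquad |T|(x)\le C\min\{e^{r(x)/2},\lambda^{-1/2}\}\,\|T\|_{H^2}.$$
Moreover $r\le3\log(1/\lambda)+C$.
\end{lemma}
\begin{proof}
Unit balls centered in $\Omega$ have area at least $c$, and $B(x,r(x)+1)$ contains one of them. The Bishop--Gromov inequality gives $|B(x,1)|\ge ce^{-r(x)}$.

As $\lambda\le1$, the bound $|B(x,1)|\ge c\lambda$ is clear if $r(x)\le1$ or if the injectivity radius at $x$ is at least $\frac1{10}$. Otherwise there is a simple geodesic loop at $x$ of length less than $\frac15$. It is noncontractible and lies in $A$, so it separates $\Omega_+$ from $\Omega_-$. Let $S$ be the side containing $\Omega_-$. The function $w=\min\{1,2d(\cdot,S)\}$ is admissible in the definition of $\lambda$, and $dw$ is supported in $B(x,1)$. Thus $\lambda\le4|B(x,1)|$.

On the universal cover we have $|T|(\tilde x)\le C\|T\|_{H^2(B(\tilde x,1))}$, by Rauch comparison, Kato's inequality and the embeddings $W^{1,2}\subset L^4$, $W^{1,4}\subset C^0$. The multiplicity of the map $B(\tilde x,1)\to\Sigma$ is at most the number of deck transformations which move $\tilde x$ by at most $2$. These transformations map the intersection of $B(\tilde x,1)$ with the Dirichlet domain to disjoint subsets of $B(\tilde x,3)$, each of area $|B(x,1)|$. So their number is at most $C/|B(x,1)|$, which proves the bound for $T$.

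Finally, lemma \ref{poincare} gives $\|e^{r/6}-1\|\le\frac12\|e^{r/6}\|$. Hence $\int e^{r/3}\le4\operatorname{Area}(h)\le C$ by Gauss--Bonnet. Restricting the integral to $B(x,1)$ gives $e^{r(x)/3}\lambda\le C$.
\end{proof}

\section{The Łojasiewicz inequality near a nodal surface}
For $0<\delta\le1$ we say that $u$ \emph{has jump} $\delta$ if
$$|u-\delta|\le\delta/2\ \text{ on }\Omega_+,\qquad |u+\delta|\le\delta/2\ \text{ on }\Omega_-.$$
We then denote by $b_\pm$ the $h_*$-mean of $u$ on $\Omega_\pm$, so that $\delta\le b_+-b_-\le3\delta$. The transition between the two values takes place on the set $Z=\{|u|\le\delta/4\}$.

\begin{prop}[Optimal Łojasiewicz inequality]\label{loja}
If $h$ is controlled and $u$ has jump $\delta$, then
$$E\le C\delta^{-2}G.$$
\end{prop}
\begin{proof}
The function $\max\{\delta/2-|u|,0\}$ vanishes on $\Omega$ and is at least $\delta/4$ on $Z$. By lemma \ref{poincare},
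\begin{equation}\label{areaZ}
|Z|\le144\,\delta^{-2}E.
\end{equation}
Let $\psi:\R\to\R$ be equal to $b_-$ on $(-\infty,-\delta/4]$, equal to $b_+$ on $[\delta/4,\infty)$, and affine in between. Then $0\le\psi'\le6$. The function $\phi=u-\psi(u)$ equals $u-b_\pm$ on $\Omega_\pm$, so lemma \ref{poincare} gives $\|\phi\|\le C\|d\phi\|\le CE^{1/2}$. Therefore
\begin{align*}
E&=\int\langle d\phi,du\rangle+\int\psi'(u)|du|^2\\
&\le\|\phi\|\,\|\Delta u\|+6|Z|^{1/2}\Big(\int|du|^4\Big)^{1/2}\le C\delta^{-1}E^{1/2}G^{1/2}.\qedhere
\end{align*}
\end{proof}

The constant in proposition \ref{loja} is large when $\delta$ is small. We also need an inequality whose constants do not depend on $\delta$.

\begin{lemma}[Energy and capacity]\label{capacity}
If $h$ is controlled and $u$ has jump $\delta$, then
$$\delta^2\lambda\le E\le C(G+\delta^2\lambda),\qquad \int_Z|du|^2\ge\tfrac14\delta^2\lambda.$$
\end{lemma}
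\begin{proof}
For the lower bounds, truncate $u$ at $\pm\delta/2$ or at $\pm\delta/4$ and use the definition of $\lambda$. For the upper bound let $w$ be the minimizer in that definition, and put $w'=b_-+(b_+-b_-)w$ and $\phi=u-w'$. Then $\|dw'\|\le3\delta\lambda^{1/2}$, and $\|\phi\|\le C\|d\phi\|$ by lemma \ref{poincare}. Hence
$$\|d\phi\|^2=-\int\phi\,\Delta u-\int\langle d\phi,dw'\rangle\le C\|d\phi\|\big(G^{1/2}+\delta\lambda^{1/2}\big),$$
and $E^{1/2}\le\|d\phi\|+\|dw'\|$ gives the claim.
\end{proof}

\section{Energy estimates}
In this section we consider a solution of the reduced flow with $|W|\le\eta\le\frac12$. By \eqref{con} we then have $-1\le K\le-\frac78$. The constants depend only on the order of differentiation. As usual $S*T$ denotes a linear combination of contractions of $S\otimes T$. Commuting covariant derivatives produces curvature terms, for which \eqref{con} and \eqref{moser} give
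\begin{equation}\label{curvterm}
\|\nabla^aK*\nabla^bT\|\le C\big(\|T\|_{H^{a+b}}+\|T\|_{C^0}\|W\|_{H^{a+b}}\big).
\end{equation}

\begin{lemma}[Elliptic estimates]\label{elliptic}
We have $\frac12\le N\le1$ and
$$\|n\|_{C^1}\le C\eta^2,\qquad\|q\|_{C^0}\le C\eta,\qquad\|n\|_{H^2}\le C\eta D^{1/2}.$$
For every $j\ge0$,
$$\|n\|_{H^{j+2}}\le C\eta\|W\|_{H^j},\qquad\|\sigma\|_{H^{j+1}}\le C\|W\|_{H^j},\qquad\|q\|_{H^j}\le C\|W\|_{H^j}.$$
\end{lemma}
\begin{proof}
Equation \eqref{lapse} reads $-\Delta N+(2+\rho)N=2$, so $2/(2+\eta^2)\le N\le1$ by the maximum principle. Thus $|n|+|\Delta n|\le C\eta^2$, and the interior gradient estimate bounds $dn$.

Since $|K|\le1$, integration by parts gives $\|T\|_{H^2}\le C(\|\Delta T\|+\|T\|)$ for all tensors. Multiplying \eqref{lapse} by $n$ gives $\|n\|\le\frac12\|\rho\|$. Hence $\|n\|_{H^2}\le C\|\rho\|\le C\eta D^{1/2}$. For higher derivatives we use
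\begin{equation}\label{comm}
\Delta\nabla^jT=\nabla^j\Delta T+\sum_{a+b=j}\nabla^aK*\nabla^bT.
\end{equation}
Together with \eqref{moser} and \eqref{curvterm} this gives $\|n\|_{H^{j+2}}\le C(\|n\|_{H^j}+\eta\|W\|_{H^j})$, and the bound for $n$ follows by induction. The bounds for $q$ follow from its definition and \eqref{moser}.

A trace free symmetric tensor on a surface satisfies $\Delta\sigma=2(\nabla\dv\sigma)^\circ+2K\sigma$. We insert $\dv\sigma=v\,du$, apply \eqref{comm}, pair with $\nabla^j\sigma$ and integrate by parts. The result is
$$\|\nabla^{j+1}\sigma\|^2\le C\|\nabla^{j+1}\sigma\|\,\|v\,du\|_{H^j}+C\|W\|_{H^j}^2,$$
and \eqref{moser} completes the proof.
\end{proof}

For $m\ge2$ put $V=\nabla^mv$, $Y=\nabla^mu$ and $U=\nabla^mdu$. We regard $U$ as a one-form with values in $m$-tensors, the form index being that of $du$. Define
$$F_m=\|U\|^2+\|V\|^2+\int\langle V,Y\rangle.$$

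\begin{lemma}[Higher order energies]\label{higher}
We have
$$c\|W\|_{H^m}^2-C\mc E\le F_m\le C\|W\|_{H^m}^2,\qquad \dot F_m\le(C\eta-c)\|W\|^2_{H^m}+C\mc E.$$
\end{lemma}
\begin{proof}
By the estimate for $\sigma$ in lemma \ref{elliptic},
\begin{equation}\label{coercive}
\|W\|_{H^m}^2\le\|U\|^2+\|V\|^2+C\|W\|^2_{H^{m-1}}.
\end{equation}
Since $\|Y\|\le\|W\|_{H^{m-1}}$, the first claim follows from \eqref{interp}.

Put $\mc R=\eta\|W\|_{H^m}+\|W\|_{H^{m-1}}$ and write $\equiv$ for equality up to terms of $L^2$ norm at most $C\mc R$. We claim that
\begin{equation}\label{system}
\dot U\equiv N\nabla V,\qquad\dot V\equiv-V+N\dv U,\qquad\dot Y\equiv V,\qquad\nabla Y\equiv U.
\end{equation}
To see this, differentiate \eqref{evu}. Three kinds of error terms occur.
\begin{enumerate}
\item Commuting $\partial_\tau$ with $\nabla$ gives terms $\nabla^aq*\nabla^bW$ with $a+b\le m$.
\item The lapse gives the terms $\nabla^m(nv)$ and $\nabla^a(dn)*\nabla^bW$ with $a+b\le m$.
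\item Reordering covariant derivatives gives terms $\nabla^aK*\nabla^bW$ with $a+b\le m-1$, possibly multiplied by $N$.
\end{enumerate}
The first two kinds are bounded by $C\eta\|W\|_{H^m}$, by \eqref{moser} and lemma \ref{elliptic}. The third kind is bounded by $C\|W\|_{H^{m-1}}$, by \eqref{curvterm}. This proves \eqref{system}.

We now integrate by parts. The terms containing $dn$, and those coming from the time derivatives of the inner product and the area element, are at most $C\eta\|W\|^2_{H^m}$. Up to errors of size $C\mc R\|W\|_{H^m}$ we obtain
$$\frac d{d\tau}\big(\|U\|^2+\|V\|^2\big)=-2\|V\|^2,\qquad\frac d{d\tau}\int\langle V,Y\rangle=\|V\|^2-\|U\|^2.$$
So $\dot F_m\le-\|U\|^2-\|V\|^2+C\mc R\|W\|_{H^m}$. Now apply \eqref{coercive} and \eqref{interp}.
\end{proof}

\begin{cor}[Continuation]\label{continuation}
If $|W|\le\frac12$ on a finite interval $[0,T)$, then the solution extends beyond $T$.
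\end{cor}
\begin{proof}
By \eqref{mono}, lemma \ref{higher} and Gronwall's inequality, every norm $\|W\|_{H^m}$ is bounded on $[0,T)$. The metrics are uniformly equivalent because $q$ is bounded, so they have a uniform Sobolev constant. Hence all covariant derivatives of $W$, $n$ and $q$ are bounded. Integrating \eqref{evh} and \eqref{evu} shows that the solution converges smoothly to polarized data at time $T$, from which it can be restarted.
\end{proof}

From now on let $X=\|W\|_{H^6}$. The next proposition turns any bound of $E$ in terms of $G$ into decay of $X$.

\begin{prop}[Lyapunov functions]\label{lyapunov}
There is $\eta_1\in(0,\frac12]$ with the following property. For every $a\ge1$ there are constants $\kappa_a,C_a>0$ and a functional $L_a$ such that, along every solution with $|W|\le\eta_1$,
$$C_a^{-1}X^2\le L_a\le C_aX^2,\qquad\dot L_a\le-\kappa_aL_a+C_a\max\{E-aG,0\}.$$
\end{prop}
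\begin{proof}
Let $I=\int(\langle\sigma,P\rangle+v\,\Delta u)$. By \eqref{evh}, \eqref{evu} and lemma \ref{elliptic},
$$\|\dot\sigma-NP\|+\|\dot v-N\Delta u\|\le CD^{1/2}.$$
We also have $\partial_\tau du=d(Nv)$ and $\partial_\tau\Delta u=\Delta(Nv)+q*\nabla du+\nabla q*du$. So $P$, $\Delta u$ and their time derivatives have $L^2$ norm at most $CX$. Since $N\ge\frac12$, it follows that
$$|I|\le C_1D^{1/2}X,\qquad\dot I\ge\tfrac14G-C_1D^{1/2}X$$
for some constant $C_1$. Choose $\eta_1$ small and enlarge $C_1$ so that lemma \ref{higher} gives
$$c_1X^2-C_1\mc E\le F_6\le C_1X^2,\qquad\dot F_6\le-c_1X^2+C_1(D+E).$$
Define
$$L_a=\mc E+\epsilon F_6-4C_1a\epsilon I.$$
If $\epsilon>0$ is small in terms of $a$, then $C_1\epsilon\le\frac14$ and
$$4C_1^2a\epsilon D^{1/2}X\le\tfrac14D+16C_1^4a^2\epsilon^2X^2\le\tfrac14D+\tfrac12c_1\epsilon X^2.$$
As $D\le2\mc E\le X^2$, we get $\frac12c_1\epsilon X^2\le L_a\le CX^2$. By \eqref{mono} we have $\dot{\mc E}\le-\frac12D$, and therefore
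$$\dot L_a\le-\tfrac12c_1\epsilon X^2+C_1\epsilon(E-aG).\qedhere$$
\end{proof}

\section{Convergence of the reduced flow}
We first construct data whose energy is concentrated in the annulus.

\begin{lemma}[Initial data]\label{data}
There is a constant $\Lambda$ such that the following holds for all small $\delta>0$ and all $\lambda_0>0$. There are polarized data with
\begin{equation}\label{initial}
\begin{gathered}
\tfrac12h_*<h<2h_*\text{ on }\Omega,\qquad|u\mp\delta|<\delta/4\text{ on }\Omega_\pm,\\
|W|<\Lambda\delta,\qquad X^2<\Lambda\delta^2\lambda,\qquad\lambda<\lambda_0.
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
For small $\ell$, the unit neighborhood of $\gamma$ in $h^\ell$ is an embedded collar contained in $A$. Its metric is $ds^2+\ell^2\cosh^2\!s\,d\theta^2$ with $|s|\le1$ and $\theta\in\R/\mathbb Z$. Let $u$ be $\delta$ times a fixed smooth function of $s$ which equals $\pm1$ near $s=\pm1$, and extend it by $\pm\delta$ to $\Sigma_\pm$. Then $|\nabla^ju|\le C_j\delta$ with respect to $h^\ell$, and $du$ is supported in a set of area at most $C\ell$.

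Take $\sigma=0$, $v=0$ and $h=e^{2\phi}h^\ell$. The constraints \eqref{con} reduce to
$$-\Delta_{h^\ell}\phi+e^{2\phi}=1+\tfrac12|du|^2_{h^\ell}.$$
Constant sub- and supersolutions give a smooth solution with $0\le\phi\le C\delta^2$. Interior estimates on the hyperbolic plane give $|\nabla^j\phi|\le C_j\delta^2$. Hence $|W|\le C\delta$ and $X^2\le C\delta^2\ell$, and the first line of \eqref{initial} holds for small $\delta$ and $\ell$. Finally $\ell/\pi\le\lambda\le\delta^{-2}E\le C\ell$, by \eqref{modulus} and the definition of $\lambda$. Now take $\ell$ small.
\end{proof}

We fix this $\Lambda$. The conditions \eqref{initial} are open, and they define the set of data in theorem \ref{main1}. The following theorem is the core of the proof.

\begin{thm}[Trapping and energy decay]\label{trapping}
For every sufficiently small $\delta>0$ there are $\lambda_0,\kappa,C_\delta>0$ such that the reduced flow with initial data satisfying \eqref{initial} exists for all $\tau\ge0$. At all times $h$ is controlled, $u$ has jump $\delta$, and
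$$X^2\le C\delta^2\lambda,\qquad\|W\|_{C^4}\le C\delta,\qquad X\le C_\delta\lambda_0^{1/2}e^{-\kappa\tau}.$$
Furthermore $\lambda(0)e^{-C\tau}\le\lambda\le C_\delta^2\delta^{-2}\lambda_0e^{-2\kappa\tau}$. The constant $C$ does not depend on $\delta$.
\end{thm}
\begin{proof}
We choose the constants in the order $\eta\le\eta_1$, $\delta$, $\lambda_0$. Call the solution \emph{good} at time $\tau$ if $|W|\le\eta$, $h$ is controlled and $u$ has jump $\delta$. If $\Lambda\delta<\eta$ and $\lambda_0<1$, it is good for a short time. Let $T$ be the supremum of the times up to which it exists and is good. We work on $[0,T)$.

\emph{Step 1: pointwise bounds.} For a fixed function $w$, the density $|dw|^2dA$ changes at a relative rate of at most $C|q|$. So $\log\lambda$ is Lipschitz in $\tau$, and
\begin{equation}\label{slow}
|\dot\lambda|\le C\eta\lambda
\end{equation}
almost everywhere. Let $a\ge1$ be the constant in the upper bound of lemma \ref{capacity}. It depends on neither $\eta$ nor $\delta$, and $E-aG\le a\delta^2\lambda$. Fix $\eta$ so small that $C\eta\le\kappa_a/2$ in \eqref{slow}. Proposition \ref{lyapunov} gives
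$$\frac d{d\tau}\frac{L_a}\lambda\le-\frac{\kappa_a}2\frac{L_a}\lambda+C\delta^2.$$
Initially $L_a/\lambda\le C\delta^2$, and so $X^2\le C\delta^2\lambda$ on $[0,T)$. The factor $\lambda$ is exactly what is lost in the Sobolev inequality. Lemma \ref{sobolev} yields
$$\|W\|_{C^4}\le C\lambda^{-1/2}X\le C\delta.$$
We take $\delta$ so small that this is less than $\eta/2$.

\emph{Step 2: decay.} By proposition \ref{loja} we have $E\le a'G$ with $a'=C\delta^{-2}$. So $\dot L_{a'}\le-\kappa_{a'}L_{a'}$, and
$$X\le C_\delta\lambda_0^{1/2}e^{-\kappa\tau},\qquad\kappa=\kappa_{a'}/2,$$
where $C_\delta$ and $\kappa$ do not depend on $\lambda_0$. Lemma \ref{capacity} gives $\lambda\le\delta^{-2}X^2$. This is less than $\frac12$ if $\lambda_0$ is small.

\emph{Step 3: finite length.} On $\Omega$ we have $r=0$, so lemmas \ref{sobolev} and \ref{elliptic} give $|\dot h|+|\dot u|\le CX$ there. Hence
$$\int_0^T\max_\Omega\big(|\dot h|+|\dot u|\big)\,d\tau\le CC_\delta\kappa^{-1}\lambda_0^{1/2}.$$
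If $\lambda_0$ is small in terms of $\delta$, it follows that $\frac13h_*\le h\le3h_*$ on $\Omega$ and $|u\mp\delta|\le3\delta/8$ on $\Omega_\pm$.

Thus the bounds on $|W|$, $\lambda$, $h|_\Omega$ and $u|_\Omega$ all hold on $[0,T)$ with a margin, and the curvature bounds follow from the bound on $|W|$. If $T$ were finite, the solution would extend by corollary \ref{continuation} and remain good beyond $T$. So $T=\infty$. The bounds for $\lambda$ follow from step 2 and \eqref{slow}.
\end{proof}

For the rest of the paper we consider a solution as in theorem \ref{trapping}, and we fix interior points $x_\pm\in\Omega_\pm$.

\begin{lemma}[The neck]\label{neck}
At all times
$$|u|\le C\delta,\qquad\max_\Sigma|du|\ge c\delta,$$
and
$$2\log(1/\lambda)-C\le d(\Omega_+,\Omega_-)\le\diam(\Sigma,h)\le12\log(1/\lambda)+C.$$
\end{lemma}
\begin{proof}
The function $\phi=\max\{|u|-2\delta,0\}$ vanishes on $\Omega$, so $\|\phi\|^2\le9E\le C\delta^2\lambda$. Every unit ball has area at least $c\lambda$ and therefore contains a point where $\phi\le C\delta$. Since $|du|\le C\delta$, the first bound follows. By \eqref{areaZ} we have $|Z|\le C\lambda$, and the second bound follows from lemma \ref{capacity}.

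Lemma \ref{sobolev} gives $|du|\le Ce^{r/2}\delta\lambda^{1/2}$. Along a shortest geodesic from $\Omega_-$ to $\Omega_+$, of length $d$, we have $r\le\min\{s,d-s\}$ at arclength $s$. Integrating gives $\delta\le Ce^{d/4}\delta\lambda^{1/2}$, which is the lower bound for $d$. Since $\Sigma$ is connected and $\Omega_\pm$ have bounded diameter, $\diam(\Sigma,h)\le4\max r+C$. Lemma \ref{sobolev} gives the upper bound.
\end{proof}

\begin{prop}[The two limits]\label{limits}
There are disjoint open sets $U_\pm\supset\Omega_\pm$ diffeomorphic to $\Sigma_\pm$, complete hyperbolic metrics $h_\pm$ of finite area on $U_\pm$, and constants $c_-<c_+$, such that
$$h\to h_\pm,\qquad u\to c_\pm,\qquad N\to1$$
in $C^4_{\rm loc}(U_\pm)$ as $\tau\to\infty$. For each $R$, the balls $B_{h(\tau)}(x_\pm,R)$ with $\tau$ large lie in a fixed compact subset of $U_\pm$.
\end{prop}
\begin{proof}
We treat the sign $+$, and constants may now depend on $\delta$. By lemmas \ref{sobolev} and \ref{elliptic} and theorem \ref{trapping},
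\begin{equation}\label{local}
|\nabla^jW|+|\nabla^jn|+|\nabla^jq|\le Ce^{r/2-\kappa\tau}\qquad(0\le j\le4).
\end{equation}
Let $B$ be the closed ball $\bar B_{h(\tau_1)}(x_+,R)$. For $\tau\ge\tau_1$, as long as $h(\tau)\le4h(\tau_1)$ on $B$, we have $r\le2R$ on $B$. The time integral of $|q|$ at any point of $B$ is then at most $Ce^{R-\kappa\tau_1}$. If $\tau_1$ is large in terms of $R$, we conclude that
\begin{equation}\label{bilip}
\tfrac12h(\tau_1)\le h(\tau)\le2h(\tau_1)\quad\text{on }B,\text{ for all }\tau\ge\tau_1.
\end{equation}
Integrating \eqref{local} now shows that $h$ and $u$ converge in $C^4$ on $B$, and that $W$ and $n$ tend to zero there.

Let $U_+$ be the union of the interiors of all these balls. It is connected and contains $\Omega_+$. By \eqref{bilip} each $B$ lies in the interior of a later and larger ball, so it is a compact subset of $U_+$. Also by \eqref{bilip}, $B$ contains $B_{h(\tau)}(x_+,R/2)$ for all $\tau\ge\tau_1$, and every path from $x_+$ which leaves $B$ has length at least $R/2$ in the limit metric $h_+$. So $h_+$ is complete. It has curvature $-1$ by \eqref{con}. The limit of $u$ is a constant $c_+\ge\delta/2$. In the same way $c_-\le-\delta/2$, and hence $U_+\cap U_-=\emptyset$.

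Since $\mc E\to0$, we have
$$\operatorname{Area}(h_+)+\operatorname{Area}(h_-)\le\lim_{\tau\to\infty}\operatorname{Area}(h)=-2\pi\chi(\Sigma).$$
So $U_\pm$ have finite type, and Gauss--Bonnet gives $\chi(U_+)+\chi(U_-)\ge\chi(\Omega_+)+\chi(\Omega_-)$. On the other hand, $U_\pm\setminus\operatorname{int}\Omega_\pm$ is a connected subsurface of $A$ with one boundary circle. It is not a disc, because this circle is noncontractible. Thus its Euler characteristic is at most zero, with equality only for a half open annulus. Equality must hold for both signs, so $U_\pm$ is diffeomorphic to $\Sigma_\pm$.
\end{proof}

\section{The four-dimensional spacetime}
It remains to translate these results into statements about $\mathbf g$. We decrease $\delta$ finitely many more times. By theorem \ref{trapping} and lemma \ref{neck}, $u$ and the first four covariant derivatives of $W$ are $O(\delta)$. Differentiate \eqref{lapse}--\eqref{evu} in $\tau$ and use the maximum principle and the Schauder estimate for $\Delta-2-\rho$. Each time derivative costs one spatial derivative of $W$. We obtain that
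\begin{equation}\label{C3}
u,\ n,\ q\ \text{ and their space-time derivatives up to order three are }O(\delta),
\end{equation}
uniformly for $\tau\ge0$.

\begin{lemma}[Completeness and curvature]\label{spacetime}
The metric $\mathbf g$ on $\{\tau\ge0\}$ is future causally geodesically complete. On every slice $\{\tau\}\times\Sigma\times S^1$,
$$c\delta\le e^{2\tau}\max|\Rm|\le C\delta.$$
\end{lemma}
\begin{proof}
For completeness we use the standard argument of \cite{CBC}. With $t=e^\tau$, the lapse of $\mathbf g$ is $\mc N=e^{-u/\sqrt2}N=1+O(\delta)$. The spatial gradient of $\log\mc N$ is $O(\delta/t)$, and the second fundamental form $k$ of the slices has eigenvalues $t^{-1}(1,1,0)+O(\delta/t)$. Write the tangent of a future directed causal geodesic as $p\nu+\xi$, where $\nu$ is the unit normal, $\xi$ is tangent to the slice and $|\xi|\le p$. In an affine parameter $s$,
$$\frac{dt}{ds}=\frac p{\mc N},\qquad\frac{dp}{ds}=-k(\xi,\xi)-p\,\xi(\log\mc N)\le\frac{C\delta p^2}t.$$
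So $p=O(t^{1/2})$ if $\delta$ is small. The slices are compact, so $t\to\infty$ along an inextendible geodesic, and $s=\int\mc Np^{-1}dt$ diverges.

Let $e_z$ be the unit vector along the circles. By the curvature formula for warped products, $\Rm(\cdot,e_z,e_z,\cdot)$ is, up to sign,
$$\mc S=\tfrac1{\sqrt2}\bar\nabla^2u+\tfrac32\,du\otimes du-\tfrac12\bar g(du,du)\,\bar g,$$
where $du$ is here the space-time differential. As $\mathbf g$ is Ricci flat and the orthogonal complement of $e_z$ has dimension three, $\mc S$ determines $\Rm$ linearly, and their norms are comparable. In a frame consisting of $N^{-1}\partial_\tau$ and an $h$-orthonormal basis, the spatial and mixed components of $\bar\nabla^2u$ are
$$\nabla^2u-v(h+\sigma)\qquad\text{and}\qquad dv-du-\sigma(\nabla u,\cdot).$$
The remaining component is the trace of the spatial one, by the wave equation. This proves the upper bound.

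Put $\mu=e^{2\tau}\max|\Rm|+\delta^2$. The same formulas give $|\nabla^2u-vh|+|dv-du|\le C\mu$. Along a unit speed geodesic of $h$, defined on all of $\R$, the bounded functions $u'\pm v$ therefore satisfy
$$(u'\pm v)'=\pm(u'\pm v)+O(\mu).$$
A bounded solution of such an equation on $\R$ is $O(\mu)$. Hence $|du|\le C\mu$ everywhere, and lemma \ref{neck} gives $\mu\ge c\delta$. For small $\delta$ this is the lower bound.
\end{proof}

In particular $\{\tau\ge0\}$ is the whole future of the initial slice in the maximal globally hyperbolic development, because every point of that future is reached by a timelike geodesic from the initial slice.

\begin{lemma}[Constant mean curvature slices]\label{cmc}
For every $t\ge e$ there is a smooth function $f_t$ on $\Sigma$, with $\|f_t\|_{C^{2,1/2}}\le C\delta$ with respect to $h(\log t)$, such that
$$M_t=\{\tau=\log t+f_t\}$$
has mean curvature $2/t$ with respect to $\mathbf g$. These hypersurfaces foliate the future of $M_e$, and $f_t\to c_\pm/\sqrt2$ in $C^1_{\rm loc}(U_\pm)$ as $t\to\infty$.
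\end{lemma}
\begin{proof}
Put $s=\tau-\log t\in[-1,1]$, $y=z/t$ and $h_t=h(\log t)$. Then
\begin{equation}\label{rescaled}
t^{-2}\mathbf g=e^{2s-\sqrt2u}(-N^2ds^2+h)+e^{\sqrt2u}dy^2.
\end{equation}
By \eqref{C3} this metric is $C\delta$-close in $C^3$ to $e^{2s}(-ds^2+h_t)+dy^2$. So the mean curvature of a graph $s=f$, with $f$ in a fixed small ball of $C^{2,1/2}$, has the form
$$2+(\Delta_{h_t}-2)f+Q(f),$$
where $\|Q(0)\|_{C^{0,1/2}}\le C\delta$ and
$$\|Q(f)-Q(f')\|_{C^{0,1/2}}\le C\big(\delta+\|f\|_{C^{2,1/2}}+\|f'\|_{C^{2,1/2}}\big)\|f-f'\|_{C^{2,1/2}}.$$
The inverse of $\Delta_{h_t}-2:C^{2,1/2}\to C^{0,1/2}$ is bounded uniformly in $t$, by the maximum principle and the Schauder estimate on the universal cover. By the contraction principle, a fixed small ball contains exactly one $f_t$ whose graph has mean curvature $2$, and its norm is at most $C\delta$. It is smooth by elliptic regularity and depends smoothly on $t$ by the implicit function theorem.

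The normal velocity $\beta$ of the family $M_t$ satisfies $-\Delta\beta+|k|^2\beta=2t^{-2}$ on $M_t$, so it is positive. Thus $\log t+f_t(x)$ has positive derivative in $t$ and tends to infinity. This gives the foliation.

By proposition \ref{limits} and \eqref{C3}, the metric \eqref{rescaled} converges in $C^2_{\rm loc}$ over $U_\pm$ to
$$e^{2s-\sqrt2c_\pm}(-ds^2+h_\pm)+e^{\sqrt2c_\pm}dy^2.$$
Any $C^2_{\rm loc}$ subsequential limit of $f_t$ has $C^{2,1/2}$ norm at most $C\delta$, and its graph has mean curvature $2$ in this metric. The constant $c_\pm/\sqrt2$ has the same properties. The contraction argument applies equally on the complete surface $(U_\pm,h_\pm)$, so the two coincide.
\end{proof}

\begin{proof}[Proof of theorems \ref{main1} and \ref{main2}]
Fix a small $\delta$ and the corresponding $\lambda_0$, and take the data satisfying \eqref{initial}. This set is open, and it is nonempty by lemma \ref{data}. Completeness and the foliation are given by lemmas \ref{spacetime} and \ref{cmc}. The $M_t$ are compact spacelike graphs over a Cauchy surface, and hence are Cauchy surfaces.

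By \eqref{C3} and the formula for $\mc S$, the components of $e^{2\tau}\Rm$ have $\tau$-derivative $O(\delta)$. Passing from the slice $\tau=\log t$ to $M_t$ therefore changes them by $O(\delta^2)$, and the unit normal tilts by $O(\delta)$. So the curvature bounds of lemma \ref{spacetime} hold on $M_t$ with different constants.

The projection $(M_t,t^{-2}g_t)\to(\Sigma,\hat h_t)$ is a Riemannian submersion with fibers of length $O(1/t)$, where
$$\hat h_t=e^{2f_t-\sqrt2u}\big(h-N^2df_t\otimes df_t\big)$$
and $h$, $u$, $N$ are evaluated at $\tau=\log t+f_t$. The metrics $\hat h_t$ and $h(\log t)$ are uniformly equivalent. By theorem \ref{trapping}, $\log(1/\lambda)$ is comparable to $\log t$ for large $t$. Lemma \ref{neck} now gives the diameter bounds and the lower bound for the distance between $p_+(t)$ and $p_-(t)$. The capacity of $A$ with respect to $\hat h_t$ is at most $C\lambda$, so part (3) of theorem \ref{main2} follows from \eqref{modulus}.

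Finally, proposition \ref{limits} and lemma \ref{cmc} show that $\hat h_t\to h_\pm$ locally uniformly on $U_\pm$, and that $\hat h_t$-balls of fixed radius about $x_\pm$ stay in compact subsets of $U_\pm$. This proves part (1). The circles through $p_\pm(t)$ have lengths converging to $2\pi e^{c_\pm/\sqrt2}$, and $c_+-c_-\ge\delta$. This completes the proof of part (2).
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} M. T. Anderson, \emph{On long-time evolution in general relativity and geometrization of 3-manifolds}, Comm. Math. Phys. 222 (2001), 533--567.
\bibitem{AM} L. Andersson and V. Moncrief, \emph{Einstein spaces as attractors for the Einstein flow}, J. Differential Geom. 89 (2011), 1--47.
\bibitem{Ba} R. H. Bamler, \emph{Long-time behavior of 3 dimensional Ricci flow: Introduction}, arXiv:1411.6658.
\bibitem{BR} A. Bellati and M. Reiris, \emph{Stability of the double-cusp spacetimes and long-time geometrizations}, arXiv preprint.
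\bibitem{CB} Y. Choquet-Bruhat, \emph{General relativity and the Einstein equations}, Oxford University Press, 2009.
\bibitem{CBC} Y. Choquet-Bruhat and S. Cotsakis, \emph{Global hyperbolicity and completeness}, J. Geom. Phys. 43 (2002), 345--350.
\bibitem{CBM} Y. Choquet-Bruhat and V. Moncrief, \emph{Future global in time Einsteinian spacetimes with $U(1)$ isometry group}, Ann. Henri Poincaré 2 (2001), 1007--1064.
\bibitem{FM} A. E. Fischer and V. Moncrief, \emph{The reduced Einstein equations and the conformal volume collapse of 3-manifolds}, Classical Quantum Gravity 18 (2001), 4493--4515.
\bibitem{Ha} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982), 255--306.
\bibitem{HJ} A. Haraux and M. A. Jendoubi, \emph{Convergence of solutions of second-order gradient-like systems with analytic nonlinearities}, J. Differential Equations 144 (1998), 313--320.
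\bibitem{Hu} C. Hummel, \emph{Gromov's compactness theorem for pseudo-holomorphic curves}, Birkhäuser, 1997.
\bibitem{Lo} J. Lott, \emph{Collapsing in the Einstein flow}, Ann. Henri Poincaré 19 (2018), 2245--2296.
\bibitem{LS} J. Lott and N. Sesum, \emph{Ricci flow on three-dimensional manifolds with symmetry}, arXiv:1102.4384.
\bibitem{McK} H. P. McKean, \emph{An upper bound to the spectrum of $\Delta$ on a manifold of negative curvature}, J. Differential Geom. 4 (1970), 359--366.
\bibitem{Re} M. Reiris, \emph{The ground state and the long-time evolution in the CMC Einstein flow}, Ann. Henri Poincaré 10 (2010), 1559--1604.
\bibitem{RR} C. Robertson and M. Rupflin, \emph{Finite-time degeneration for variants of Teichmüller harmonic map flow}, arXiv:1807.06363.
\bibitem{Sch} L. Schiemanowski, \emph{Stability of the spinor flow}, arXiv preprint, June 2017.
\end{thebibliography}

\end{document}
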